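# The Beale–Kato–Majda vorticity criterion fails for the 2D Boussinesq equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, finite-energy solution of the unforced inviscid Boussinesq equations that blows up at a finite time $T$, although $\|\omega(t)\|_{L^\infty}$ grows more slowly than every negative power of $T-t$. So no condition $\omega\in L^p(0,T;L^\infty)$ with $p<\infty$ is a continuation criterion, in the plane or in the half-plane. The case $p=1$ answers a question raised by Choi, Hou, Kiselev, Luo, Šverák and Yao, among others. The proof is self-contained and uses no computer assistance.

## 1. Introduction

We consider
$$
u_t+u\cdot\nabla u+\nabla p=\theta e_2,\qquad \theta_t+u\cdot\nabla\theta=0,\qquad \operatorname{div}u=0. \tag{1.1}
$$
The vorticity $\omega=\partial_1u_2-\partial_2u_1$ satisfies $\omega_t+u\cdot\nabla\omega=\partial_1\theta$. For the 3D Euler equations, Beale, Kato and Majda [BKM] proved that a smooth solution continues past $T$ if
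$$
\int_0^T\|\omega(t)\|_{L^\infty}\,dt<\infty. \tag{1.2}
$$
We ask whether the same holds for (1.1).

### Previous results

Smooth solutions of (1.1) continue if $\nabla u$ or $\nabla\theta$ belongs to $L^1_tL^\infty_x$; see [CN, D]. In 1994, E and Shu [ES] stated a criterion involving only $\|\omega\|_{L^\infty}$. Danchin [D] found a gap in the proof and left its validity open.

The sufficiency of (1.2) is posed as an open problem in [CHKLSY, §2.1], [CKY] and [CW]. Chae and Wolf [CW] proved that (1.2) suffices if, in addition, $(T-t)^2\|\nabla\theta\|_{L^\infty}$ is bounded.

Blowup itself is now known in several settings:

- Chen and Hou proved it in the half-plane, for $C^{1,\alpha}$ data [CH1] and, with computer assistance, for smooth data [CH2].
- Elgindi and Pasqualotto [EP] treated $C^{1,\alpha}$ data in the plane.
- Forced blowup was obtained in [CLM] and, with smooth forcing, in [AB].
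- After the Euler construction [O], unforced blowup from smooth data was proved on $\mathbb T^2$ by Chen, Hou and Xiang, and on $\mathbb R^2$ by Shao, Wei and Zhang; see [SWZ, §1 and Theorem 1.4].

To my knowledge, no singular solution satisfying (1.2) was known.

### The new result

**Theorem 1.** *For every $c>0$ there is a solution $(u,\theta)\in C^\infty([0,1);H^\infty(\mathbb R^2))$ of (1.1) such that*
$$
\lim_{t\uparrow1}|\nabla\theta(t,0)|=\infty,
$$
*while, for $0\le t<1$,*
$$
\|\partial_2u_1(t)\|_{L^\infty}+\|\partial_1u_2(t)\|_{L^\infty}+(1-t)\|\partial_1\theta(t)\|_{L^\infty}
\le c\exp\Big(10\sqrt{\log\tfrac1{1-t}}\Big). \tag{1.3}
$$
*In particular, $\omega\in L^p(0,1;L^\infty)$ for every $p<\infty$.*

In this solution $\theta$ is even in $x_1$, $\omega$ is odd in $x_1$, and $u_2=0$ on $\{x_2=0\}$. Its restriction is therefore also a counterexample in the half-plane and symmetry class of [CHKLSY]. We do not decide whether blowup can occur with bounded vorticity.

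### Idea of the proof

Near the origin, heavy fluid lies above light fluid, so an exponentially small cellular perturbation can grow. It has a hyperbolic point at the origin, where its strain is nonzero and its vorticity vanishes.

We let each perturbation reach only a tiny amplitude $\delta$. We nest many more than $1/\delta$ of them, each inside the nearly irrotational core of the previous one. Their strains add, but their vorticities do not. The coarser cells flatten the finer ones, which saturates the growth of the finer ones. One such batch greatly increases $|\partial_2\theta(t,0)|$, and this drives the next batch.

The resulting flow is too unstable for errors to be removed by solving a Cauchy problem. We remove them using a Carleman estimate in time. It gives a right inverse of the linearized equation whose output decays rapidly backward in time. The corrections are then negligible at the initial time, and the data remain smooth.

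Several ideas come from earlier work:

- Layer cascades are due to Córdoba, Martínez-Zoroa and Zheng [CMZ, CM].
- Removing errors by a linear problem that is not an initial value problem is a key idea of [O]. That paper uses a two-point problem and a bound on the pressure Hessian.
- Large strain from bounded vorticity on many scales appears in [BC, BL, KS].
- Solvability by duality from a Carleman estimate is classical [H].
- The expansion in Section 5 is in the spirit of [G].

Throughout, $C$ denotes absolute constants, $f_-=\max(-f,0)$, and matrices carry the operator norm. We write $(\nabla w)_{ij}=\partial_jw_i$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

## 2. Lagrangian formulation

Shift time to $I=[-1,0]$ and put $s=-t$. We will fix a large $R_0$ and then a small $\varsigma\in(0,1]$. The temperature of the particle with label $a\in\mathbb R^2$ is
$$
\theta_0(a)=-e^{R_0^2}\,a_2\,e^{-a_2^2-\varsigma^2a_1^2}.
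$$
Labels need not coincide with initial positions.

Let $\mathbb P$ be the Leray projection in $a$, and let $\mathbb Q=1-\mathbb P$. For $X=a+\mathsf x(t,a)$ with $\mathsf x\in H^2(I;H^\infty)$, put $F=\nabla X$ and
$$
\mathcal F(X)=\mathbb P\big[F^T(X_{tt}-\theta_0e_2)\big]+\mathbb Q\big[\mathsf x+\tfrac12\operatorname{adj}(\nabla\mathsf x)\mathsf x\big].
$$
Piola's identity gives
$$
\operatorname{div}\mathcal F(X)=\det F-1. \tag{2.1}
$$

We call $X$ a *solution* if $\mathcal F(X)=0$. In that case $X(t,\cdot)$ is a proper local diffeomorphism with Jacobian one, hence an area-preserving diffeomorphism. The fields $u=X_t\circ X^{-1}$ and $\theta=\theta_0\circ X^{-1}$ belong to $C_tH^\infty$ and solve (1.1). By (1.1) they are also smooth in time.

We call a vector field $w$ *symmetric* if it is real and $w(t,Oa)=Ow(t,a)$ for all $O=\operatorname{diag}(\pm1,\pm1)$. The map $\mathcal F$ is equivariant under these reflections. If $X$ is symmetric, then $X(t,0)=0$ and $F(t,0)$ is diagonal.

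The map $\mathcal F$ is quadratic:
$$
\mathcal F(X+w)=\mathcal F(X)+\mathcal Lw+\mathcal B(w,w), \tag{2.2}
$$
where
$$
\begin{aligned}
\mathcal Lw&=\mathbb P\big[F^Tw_{tt}-F_{tt}^Tw+w_2\nabla\theta_0\big]+\mathbb Q\big[\operatorname{adj}(F)w\big],\\
\mathcal B(w,\tilde w)&=\mathbb P\big[(\nabla w)^T\tilde w_{tt}\big]+\tfrac12\mathbb Q\big[\operatorname{adj}(\nabla w)\tilde w\big].
\end{aligned}
$$
Here we used that $(\nabla w)^TV+(\nabla V)^Tw$ is a gradient, and that $\operatorname{adj}(\nabla w)V$ and $\operatorname{adj}(\nabla V)w$ have the same divergence. Note that $\mathcal L$ does not differentiate $w$ in space.

Whenever $F$ is invertible, define
$$
U=F_tF^{-1},\quad \Gamma=F^{-T}\nabla\theta_0,\quad \sigma=-U_{22},\quad G=-\Gamma_2,\quad U^\flat=U-\sigma\operatorname{diag}(1,-1).
$$
For a solution, $U=(\nabla u)\circ X$ and $\Gamma=(\nabla\theta)\circ X$. We will keep the following *defect* small:
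$$
D=|U^\flat|+\sigma_-+s|\Gamma_1|+s^2\big(|GU_{21}|+(G\sigma)_-\big). \tag{2.3}
$$

## 3. A Carleman estimate

Put $g=F^TF$ and $S=F^TF_t-F_t^TF$. Then
$$
\mathcal L(F\zeta)=\mathbb P\mathcal J\zeta+\mathbb Q[(\det F)\zeta],\qquad
\mathcal J\zeta=(g\zeta_t+S\zeta)_t+(F\zeta)_2\nabla\theta_0. \tag{3.1}
$$
The formal adjoint of $\mathcal J$ is
$$
\mathcal J^*\psi=(g\psi_t)_t+S\psi_t+(\nabla\theta_0\cdot\psi)F^Te_2.
$$
For a positive Lipschitz function $\mu$ on $I$, set
$$
\kappa=\mu'/\mu,\qquad H(t)=\int_t^0\mu.
$$

**Lemma 2.** *There is an absolute constant $c_0\in(0,1)$ with the following property. Let $F\in H^2(I;L^\infty)$ have a bounded inverse. Suppose that, almost everywhere,*

- **(C1)** $\ |U|+\kappa\le c_0\mu$;
- **(C2)** $\ |U^\flat|+\sigma_-+\mu^{-1}|\Gamma_1|+\mu^{-2}\big(|GU_{21}|+(G\sigma)_-\big)\le c_0\kappa$;
- **(C3)** $\ \sigma\le c_0\kappa$ *or* $G\ge4\mu^2$.

*Then, for real $\psi\in C_c^\infty((-1,0);L^2)$ and $v=e^{-H}\psi$,*
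$$
\iint\Big(\mu|Fv_t|^2+\tfrac12\kappa\mu^2|Fv|^2\Big)\le-\iint v_t\cdot e^{-H}\mathcal J^*\psi. \tag{3.2}
$$

*Proof.* We have
$$
e^{-H}\mathcal J^*\psi=gv_{tt}+g_tv_t-2\mu gv_t-\mu g_tv-\mu'gv+\mu^2gv+S(v_t-\mu v)+(\nabla\theta_0\cdot v)F^Te_2.
$$
Write $\eta=Fv$ and $q=Fv_t$. Multiply by $-v_t$ and integrate by parts in time. Use $S^T=-S$, $g_t+S=2F^TUF$, and
$$
\partial_t\big[(\nabla\theta_0\cdot v)(Fv)_2\big]=(\Gamma\cdot q)\eta_2+(\Gamma\cdot\eta)q_2+(\Gamma\cdot\eta)(U\eta)_2.
$$
The right side of (3.2) becomes $\iint(T_1+T_2+T_3)$, where
$$
\begin{aligned}
T_1&=2\mu|q|^2-q\cdot Uq,\\
T_2&=\kappa\mu^2|\eta|^2+\mu^2\eta\cdot U\eta+\tfrac12(\Gamma\cdot\eta)(U\eta)_2,\\
T_3&=2\mu\,q\cdot U\eta+\kappa\mu\,q\cdot\eta+\tfrac12\Gamma_1(q_1\eta_2-q_2\eta_1).
\end{aligned}
$$
By (C1), $T_1\ge\frac32\mu|q|^2$.

Since $(\Gamma\cdot\eta)(U\eta)_2=(\Gamma_1\eta_1-G\eta_2)(U_{21}\eta_1-\sigma\eta_2)$, conditions (C1) and (C2) give
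$$
T_2\ge(1-Cc_0)\kappa\mu^2|\eta|^2+\mu^2\sigma(\eta_1^2-\eta_2^2)+\tfrac12G\sigma\eta_2^2.
$$
If $\sigma>c_0\kappa$, the last two terms sum to at least $\mu^2\sigma|\eta|^2$, by (C3). Otherwise $|\sigma|\le c_0\kappa$ and $G\sigma\ge-c_0\kappa\mu^2$. In both cases,
$$
T_2\ge\mu^2\big((1-Cc_0)\kappa+|\sigma|\big)|\eta|^2.
$$

Finally,
$$
|T_3|\le C\mu(|\sigma|+\kappa)|q||\eta|\le\tfrac12\mu|q|^2+Cc_0\mu^2(|\sigma|+\kappa)|\eta|^2.
$$
Taking $c_0$ small proves (3.2). ∎

## 4. Correcting an approximate solution

Suppose $1\le\mu\le M$, where $M\ge2$. **We write $A\lesssim B$ for $A\le M^CB$.**

### Norms

For functions of time, put
$$
\|f\|_{E_0}=\|e^Hf\|_{L^2(I)},\qquad \|f\|_E^2=\sum_{i=0}^2\|f^{(i)}\|_{E_0}^2.
$$
Then $\|f\|_{H^2(I)}\le\|f\|_E$ and $\sup e^H(|f|+|f'|)\lesssim\|f\|_E$. Consequently,
$$
\|hf\|_E+\|h''f\|_{E_0}+\|hf''\|_{E_0}\lesssim\|h\|_{H^2(I)}\|f\|_E. \tag{4.1}
$$

For a coefficient $h(t,a)=h_\infty+\int e^{ia\cdot\xi}\hat h(t,\xi)\,d\xi$, with $h_\infty$ constant, let
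$$
\|h\|_{(r)}=|h_\infty|+\int e^{r|\xi|}\|\hat h(\cdot,\xi)\|_{H^2(I)}\,d\xi.
$$

Let $d(\xi)$ be the distance from $\xi$ to a lattice $k_1\mathbb Z\times k_2\mathbb Z$. For $r>0$ and $\rho\ge0$, define
$$
m(\xi)=e^{r|\xi|}(1+r|\xi|)^3(1+\rho\,d(\xi))^2. \tag{4.2}
$$
This weight is reflection invariant and satisfies $1\le m(\xi+\xi')\le m(\xi)m(\xi')$. We measure corrections and errors by
$$
\|w\|_m=\|m\hat w\|_{L^2_\xi(E)},\qquad
\|f\|_m^*=\|m\widehat{\mathbb Pf}\|_{L^2_\xi(E_0)}+\|m\widehat{\mathbb Qf}\|_{L^2_\xi(E)}.
$$
Set
$$
A_m=r^{-1}\sup_{\xi_0}\Big(\int(1+r|\xi|)^{-4}\big(1+\rho\,d(\xi-\xi_0)\big)^{-4}d\xi\Big)^{1/2}.
$$
This is finite. If $\rho>0$ and $rk_1,rk_2\le1$, summing over lattice cells gives
$$
A_m\le\frac{C}{r^2\rho\sqrt{k_1k_2}}. \tag{4.3}
$$

**Lemma 3.** *We have $\|\nabla w\|_{(r)}\le CA_m\|w\|_m$ and $\|\mathcal B(w,\tilde w)\|_m^*\lesssim A_m\|w\|_m\|\tilde w\|_m$.*

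*Proof.* The first bound follows from Cauchy–Schwarz.

For the second, let $w$ and $\tilde w$ have frequencies $\xi$ and $\xi'$. Then $(\nabla w)^T\tilde w_{tt}$ is parallel to $\xi$, and $\operatorname{adj}(\nabla w)\tilde w$ is parallel to $\xi^\perp$. At frequency $\xi+\xi'$ we have $\mathbb P\xi=-\mathbb P\xi'$ and $\mathbb Q\xi^\perp=-\mathbb Q\xi'^\perp$. So the spatial symbol of $\mathcal B$ is $O(\min(|\xi|,|\xi'|))$.

If $|\xi|\le|\xi'|$, then
$$
\frac{|\xi|\,m(\xi+\xi')}{m(\xi)m(\xi')}\le\frac{C}{r(1+r|\xi|)^2}\Big[(1+\rho d(\xi))^{-2}+(1+\rho d(\xi'))^{-2}\Big].
$$
The other case is symmetric. Now apply (4.1) and Cauchy–Schwarz in the convolution. ∎

**Proposition 4.** *There is an absolute constant $C_0$ with the following property. Suppose that $\kappa\ge\frac12$, that $X$ is symmetric and satisfies (C1)–(C3), and that*
$$
\|F\|_{(0)}+\|\nabla\theta_0\|_{(0)}\le M,
$$
$$
\int(m-1)\big(\|\hat F\|_{H^2(I)}+|\widehat{\nabla\theta_0}|\big)\,d\xi+A_m\|\mathcal F(X)\|_m^*\le M^{-C_0}. \tag{4.4}
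$$
*Then there is a symmetric solution $X+w$ with $\|w\|_m\lesssim\|\mathcal F(X)\|_m^*$.*

*Proof.* By (2.1) and Lemma 3, $\|\det F-1\|_{(0)}\le CM^{-C_0}$. In particular $|F^{-1}|\lesssim1$. The implicit constants below do not depend on $C_0$.

*Step 1: solving $\mathbb P\mathcal J\zeta=f$ for divergence-free fields.* If $\psi$ is divergence free, so is $v_t$ in (3.2). We can therefore insert $\mathbb P$ there, and obtain
$$
\|e^{-H}\psi\|_{L^2_{t,a}}\lesssim\|e^{-H}\mathbb P\mathcal J^*\psi\|_{L^2_{t,a}}.
$$
Hence the functional $e^{-H}\mathbb P\mathcal J^*\psi\mapsto\iint f\cdot\psi$ is well defined and has norm $\lesssim\|e^Hf\|_{L^2}$. Apply the Riesz representation theorem on the closure of its domain. This gives a divergence-free weak solution $\zeta$, linear in $f$, with $\|e^H\zeta\|_{L^2}\lesssim\|e^Hf\|_{L^2}$.

To estimate time derivatives, let $\tilde g=\mathbb Pg\mathbb P$. On divergence-free fields this operator is positive, and its inverse has norm $\lesssim1$. The equation reads
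$$
(\tilde g\zeta)_{tt}=\partial_t\big[(\tilde g_t-\mathbb PS)\zeta\big]+f-\mathbb P\big[(F\zeta)_2\nabla\theta_0\big].
$$
Divide $I$ into intervals of length comparable to $1/M$. On each of them $e^H$ is comparable to a constant, and an identity $h''=h_1'+h_2$ implies
$$
\|h'\|_{L^2}\lesssim\|h\|_{L^2}+\|h_1\|_{L^2}+\|h_2\|_{L^2}.
$$
This bounds $e^H\zeta_t$ in $L^2_{t,a}$, and hence $e^H\zeta$ in $L^\infty_tL^2_a$. The equation then bounds $e^H\zeta_{tt}$. Thus $\|\zeta\|_{L^2_a(E)}\lesssim\|f\|_{L^2_a(E_0)}$.

*Step 2: a right inverse without the frequency weight.* To solve $\mathbb P\mathcal J\zeta+\mathbb Q\zeta=f$, set $\mathbb Q\zeta=\mathbb Qf$ and apply Step 1 to $\mathbb Pf-\mathbb P\mathcal J\mathbb Qf$. By (3.1),
$$
\mathcal L(F\zeta)=f+\mathbb Q[(\det F-1)\zeta].
$$
For large $C_0$, a Neumann series gives a right inverse of $\mathcal L$ of norm $\lesssim1$, in the norms with $m$ replaced by $1$.

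*Step 3: inserting the weight.* Submultiplicativity and evenness give
$$
|m(\xi)/m(\xi')-1|\le m(\xi-\xi')-1.
$$
Let $\mathsf m$ be the Fourier multiplier with symbol $m$. It commutes with $\mathbb P$, $\mathbb Q$ and $\partial_t$. By (4.1), (4.4) and Young's inequality, $\mathsf m\mathcal L\mathsf m^{-1}-\mathcal L$ has norm $\lesssim M^{-C_0}$ in the norms of Step 2.

A second Neumann series gives a right inverse $\mathcal R$ of $\mathcal L$ with $\|\mathcal Rf\|_m\lesssim\|f\|_m^*$. After averaging over reflections and complex conjugation, $\mathcal R$ preserves symmetry.

*Step 4: the nonlinear equation.* By Lemma 3 and (4.4), the map
$$
w\mapsto-\mathcal R\big(\mathcal F(X)+\mathcal B(w,w)\big)
$$
is a contraction on the ball of symmetric fields of radius $2\|\mathcal R\|\,\|\mathcal F(X)\|_m^*$. By (2.2), its fixed point satisfies $\mathcal F(X+w)=0$. ∎

## 5. Cellular flows in a prescribed strain

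In this section $t\in(-\infty,0]$ is a rescaled time, and primes denote time derivatives. Let $R$ be large, $\varphi=R^{-10}$ and $0<\delta\le e^{-R}$.

Call a nonnegative $C^1$ function $\beta$ *admissible* if
$$
\tfrac14(1-e^{-2\beta})\le\beta'\le3(1-e^{-\beta}). \tag{5.1}
$$
The zero function is admissible. Assume that
$$
b=\bar b+\beta,\qquad \beta\text{ is admissible},\qquad \beta(0)\le5R^4,\qquad |\bar b|\le\varphi^3,\qquad \operatorname{Lip}\bar b\le\delta. \tag{5.2}
$$

For $2\pi$-periodic functions of $\alpha\in\mathbb R^2$, consider
$$
\begin{gathered}
\varpi'+\nabla^\perp\Psi\cdot\nabla\varpi=e^{-b}\partial_1\vartheta,\qquad
\vartheta'+\nabla^\perp\Psi\cdot\nabla\vartheta=\partial_1\Psi,\\
(\varphi^2e^{-2b}\partial_1^2+e^{2b}\partial_2^2)\Psi=\varpi.
\end{gathered} \tag{5.3}
$$
As shown in Section 6.3, this is (1.1) in coordinates moving with an affine strain.

**Lemma 5.** *There are solutions of (5.3) and maps $Y=\alpha+y(t,\alpha,\nu)$, depending on an amplitude $\nu$, with the following properties.*

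**(a)** *We have $Y'=\nabla^\perp\Psi(t,Y)$, $\det\nabla Y=1$ and $\vartheta(t,Y)-Y_2=-\alpha_2$. The field $y$ is periodic, vanishes for $\nu=0$, and is symmetric for real $\nu$.*

**(b)** *All these functions are holomorphic for $|\operatorname{Im}\alpha_i|<1$ and $|\nu|<3$. There,*
$$
|\nabla\vartheta|+e^{2b}|\nabla^2\Psi|+|y|+|y'|+|y''|\le R\delta\min\{1,e^{CR^4+t/2}\}.
$$

**(c)** *We have $\nabla Y(t,0,1)=\operatorname{diag}(e^{\gamma},e^{-\gamma})$, where $0.9\delta\le\gamma(0)\le1.1\delta$, $|\gamma''|\le R\delta$, and $\beta+\gamma$ is admissible.*

*Proof.* By (5.1), $\beta$ is nondecreasing and $(e^{2\beta}-1)'\ge\frac12(e^{2\beta}-1)$. In particular $\beta(-\infty)=0$. Let $t_*\le0$ be the last time at which $\beta\le\varphi^3$. If $t_*<0$, then $e^{2\beta(t)}\ge2\varphi^3e^{(t-t_*)/2}$ for $t\ge t_*$. In all cases,
$$
|t_*|\le CR^4,\qquad \int_{t_*}^0e^{-b}\le C\log R,\qquad |b|\le2\varphi^3\ \text{ for }t\le t_*. \tag{5.4}
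$$

*Step 1: the growing mode.* Put $A=e^{2b}+\varphi^2e^{-2b}$ and $Q=(Ae^{-b})^{1/2}$. Solve
$$
q'=e^{-b}-q^2/A=(Q^2-q^2)/A
$$
with $q=Q$ at an initial time, and let that time tend to $-\infty$ along a subsequence. By comparison, the limit $q(t)$ lies between the infimum and supremum of $Q$ on $(-\infty,t]$. Using also $q'\le e^{-b}$ and (5.4), we get
$$
0.99\le q\le\min\{1.01e^{\beta/2},\,C\log R\},\qquad q=\sqrt{1+\varphi^2}+O(\varphi^3)\ \text{ for }t\le t_*.
$$
The function $z(t)=\delta\exp(-\int_t^0q/A)$ solves $(Az')'=e^{-b}z$ and satisfies
$$
0.9e^{-2\beta}\le z'/z\le1.1e^{-\beta},\qquad\quad 1-\varphi^2\le z'/z\le1\ \text{ for }t\le t_*. \tag{5.5}
$$
Thus $z\le\delta\min\{1,e^{CR^4+t/2}\}$. A solution of the linearization of (5.3) is
$$
\Psi_1=-z'\sin\alpha_1\sin\alpha_2,\qquad \varpi_1=qz\sin\alpha_1\sin\alpha_2,\qquad \vartheta_1=-z\cos\alpha_1\sin\alpha_2.
$$

*Step 2: higher orders.* We seek $(\varpi,\vartheta)=\sum_{p\ge1}\nu^p(\varpi_p,\vartheta_p)$, with trigonometric polynomials of degree at most $p$ in each variable. We require $\varpi_p$ to be odd in both variables, and $\vartheta_p$ to be even in $\alpha_1$ and odd in $\alpha_2$.

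The equations preserve these parities. So every frequency $n$ that occurs has $n_2\ne0$, and
$$
A_n:=\varphi^2e^{-2b}n_1^2+e^{2b}n_2^2\ge e^{2b}.
$$
Use the norm
$$
N_p=\sum_n\big(|\hat\varpi_p(n)|+(1+2\varphi^2)|\hat\vartheta_p(n)|\big).
$$
On frequency $n$, the linear part of (5.3) has operator norm
$$
|n_1|\max\Big\{\frac{e^{-b}}{1+2\varphi^2},\frac{1+2\varphi^2}{A_n}\Big\}.
$$
Let $p\ge2$. For $t>t_*$ this norm is at most $2pe^{-b}$. For $t\le t_*$ it is at most $p(1-\frac32\varphi^2)$. Indeed, this is immediate if $|n_1|\le1$, while $A_n\ge1+4\varphi^2-C\varphi^3$ if $|n_1|\ge2$.

Define $Z$ by $Z(t_*)=z(t_*)$, with $Z'/Z=1-\varphi^2$ before $t_*$ and $Z'/Z=3e^{-b}$ after $t_*$. The operator norm is then at most
$$
p\big(Z'/Z-\tfrac14\varphi^2e^{-b}\big). \tag{5.6}
$$
By (5.4) and (5.5),
$$
z\le Z\le R^C\delta,\qquad Z^2\le R^C\delta z.
$$

We claim that
$$
N_p\le\bar N_p:=\varphi^3p^{-3}(R\varphi^{-3}Z)^p.
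$$
This holds for $p=1$. If it holds at all orders below $p$, the quadratic source at order $p$ has norm at most
$$
Ce^{-2b}\sum_{i+j=p}ij\,\bar N_i\bar N_j\le C\varphi^3e^{-b}p\bar N_p\le\tfrac14\varphi^2e^{-b}p\bar N_p.
$$
By (5.6), $\bar N_p$ is a supersolution of the differential inequality for $N_p$. Hence the Duhamel integral from $-\infty$ converges absolutely and defines $(\varpi_p,\vartheta_p)$ with $N_p\le\bar N_p$. This proves the claim.

Since $\delta\le e^{-R}$, the series converges for $|\nu|<3$ and $|\operatorname{Im}\alpha_i|<2$. There, the functions
$$
\varpi-\nu\varpi_1,\qquad \vartheta-\nu\vartheta_1,\qquad e^{2b}(\Psi-\nu\Psi_1),
$$
and their first four spatial derivatives, are bounded by $R^CZ^2\le\delta^{1/2}z$.

Recall that $e^{2b}z'\le qz\le Cz\log R$ and $e^{-2b}z\le2z'$. Using also (5.3) and $|A_n'|\le8A_n$, we obtain, for $i\le2$,
$$
|\nabla^i\Psi|\le Cz',\qquad |\nabla^i\vartheta|+e^{2b}|\nabla^i\Psi|+|\nabla^i\Psi'|\le Cz\log R. \tag{5.7}
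$$

*Step 3: the flow.* Since $\int_{-\infty}^0z'=\delta$, the equation
$$
y(t)=\int_{-\infty}^t\nabla^\perp\Psi\big(t',\alpha+y(t')\big)\,dt'
$$
can be solved by contraction for $|\operatorname{Im}\alpha_i|<1$. Estimate (5.7) gives (b). The flow preserves area and transports $\vartheta-\alpha_2$. Since $\vartheta\to0$ at $-\infty$, this and the parities give (a).

At $\nu=1$ we have $\gamma'=-\partial_1\partial_2\Psi(t,0)=(1+O(\delta^{1/2}))z'$. Hence $\gamma=(1+O(\delta^{1/2}))z$, and (5.5) yields
$$
\tfrac14e^{-2\beta}(1-e^{-2\gamma})\le\tfrac12e^{-2\beta}\gamma\le\gamma'\le2e^{-\beta}\gamma\le3e^{-\beta}(1-e^{-\gamma}).
$$
Adding this to (5.1) shows that $\beta+\gamma$ is admissible. The bound on $\gamma''$ follows from (5.7). ∎

## 6. One batch of cells

Fix a large absolute constant $C_*$, depending on $c_0$. Let $c_1=\min\{c/3,e^{-30}c_0\}$, and set
$$
\Lambda(s)=\log(C_*/s),\qquad \Omega(s)=c_1\exp\big(10\sqrt{\log(1/s)}\big).
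$$
Then $s\Omega(s)\le c_0/2$ on $(0,1]$. We record the pointwise information in the quantity
$$
\mathcal N=\max\Big\{\frac D{\Omega(s)},\ \frac{s|U|}{\Lambda(s)^3},\ \min\Big(\frac{4s\sigma}{c_0},\ 6-\frac{s^2G}{\Lambda(s)^8}\Big)\Big\}.
$$
Both $D$ and $\mathcal N$ are locally Lipschitz functions of $(U,\Gamma)$. Their Lipschitz constants are at most $Cc_1^{-1}(1+|U|+|\Gamma|)$, uniformly in $s\in(0,1]$.

We say that a symmetric solution on $I$ has **property $P(R)$** if:

- **(P1)** $\|F\|_{(r)}\le e^{R^3}$ for some $r\in[\exp(-e^R),1]$;
- **(P2)** $|U|+D\le e^R$ and $\mathcal N\le1-1/R$ for all $t<0$ and all $a$;
- **(P3)** $G(0,0)>0$ and $|\log G(0,0)-R^2|\le e^{-R/4}$.

Given $R$, define
$$
\begin{gathered}
\varphi=R^{-10},\qquad \lambda=\varphi e^{R^2/2},\qquad \delta=e^{3R}/\lambda,\qquad L=\lceil2R^4/\delta\rceil,\\
\tau=e^{-2R},\qquad s_R=R^5/\lambda,\qquad N=\lambda\tau,\qquad M=e^{R^{26}},\qquad \varepsilon=e^{-R^{27}}.
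\end{gathered}
$$
We will add at most $L$ cells of amplitude $\delta$. They grow at a rate close to $\lambda$ during most of $[-\tau,0]$, and are negligible until $s\le s_R$. Note that $L\le e^{R^2}$ and $N\ge e^{R^2/3}$. For large $R$, any fixed positive power of $\varepsilon$ beats any fixed power of $M$.

**Proposition 6.** *Let $R\ge R_0$, where $R_0$ is sufficiently large depending only on $c$. If $X$ has property $P(R)$, there is a solution $X^+$ with property $P(R^2)$ such that, for every integer $p\ge0$,*
$$
\|X^+-X\|_{H^2(-1,-\tau;H^p)}\le C_p\exp\big(R^2-N/8+pe^{-R/2}N\big). \tag{6.1}
$$

The rest of this section proves the proposition. Write $X_0=X$, and let $r_0$ be the radius in (P1).

### 6.1 The pointwise invariant and the time weight

Let $\mathcal C(t,a)$ be the following set of pairs $(U,\Gamma)$. It always contains the old value $(U_0,\Gamma_0)(t,a)$. When $s\le s_R$, it also contains all pairs satisfying
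$$
|U|\le4\lambda,\qquad G\ge\tfrac12e^{R^2},\qquad |\Gamma|\le e^{6R^4},\qquad D\le e^{4R}. \tag{6.2}
$$
A map is *controlled with error $\epsilon_1$* if its pair $(U,\Gamma)(t,a)$ is everywhere within distance $\epsilon_1$ of $\mathcal C(t,a)$.

Put $\tilde s=s+e^{-R^5}$ and choose
$$
\mu=\max(\mu_0,\mu_1),\qquad \mu_0=\Lambda(\tilde s)^4/\tilde s,\qquad \mu_1=\tfrac14\lambda e^{-s/\tau}.
$$
Then $1\le\mu\le M$ and $\kappa\ge\frac12$. Since $\int_I\mu_0\le CR^{25}$,
$$
e^{H(t)}\le Me^{\lambda s/4},\qquad H(-\tau)\ge N/8. \tag{6.3}
$$

**Lemma 7.** *A map controlled with error $e^{-R^5/11}$ satisfies $\mathcal N\le1-1/R^2$, $|U|+D\le e^{R^2}$, and (C1)–(C3).*

*Proof.* We first show that (6.2) implies $\mathcal N\le\frac12$ when $s\le s_R$. For such $s$ we have $\log(1/s)\ge R^2/3$. Hence $\Omega\ge e^{5R}$ and $\Lambda^3\ge R^6/27$, whereas $s|U|\le4R^5$. This bounds the first two entries of $\mathcal N$.

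If $4s\sigma/c_0>\frac12$, then $s\ge c_0/(32\lambda)$. In that case $\Lambda\le R^2$ and $s^2G\ge R^{20}/C\ge6\Lambda^8$. This bounds the third entry.

All pairs in $\mathcal C(t,a)$ have size at most $e^{CR^4}$. The first two assertions now follow from (P2) and the Lipschitz bound. We verify (C1)–(C3) in three cases, which cover almost every $t$.

*Case 1: $\mu=\mu_0$ and $s\ge e^{-R^5}$.* Here
$$
\frac1{2s}\le\kappa\le\frac2s,\qquad \frac{\Lambda(s)^4}{4s}\le\mu\le\frac{\Lambda(s)^4}s.
$$
Condition (C1) follows from $s|U|\le\Lambda^3$, since $C_*$ is large. As $1/\mu\le s$, the left side of (C2) is at most $D\le\Omega\le c_0\kappa$. Finally, $\mathcal N\le1$ gives $s\sigma\le c_0/4$ or $s^2G\ge5\Lambda^8$, which implies (C3).

*Case 2: $\mu=\mu_0$ and $s<e^{-R^5}$.* Here $\frac12e^{R^5}\le\kappa\le c_0\mu/2$, while $|U|+|\Gamma|\le e^{CR^4}$. All three conditions follow.

*Case 3: $\mu_1>\mu_0$.* Here $\kappa=1/\tau=e^{2R}$. Since $\mu_1>1$, we have $s\le R^2\tau$, and therefore $\mu\ge\mu_0\ge R^2\kappa/2$.

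Also $s>s_R$, because $\mu_0>\lambda$ when $s\le s_R$. Hence $\mathcal C(t,a)$ contains only the old value, and $|U|+D\le2e^R$. Since $1/\mu\le s$, all three conditions follow again. ∎

### 6.2 The inner induction

We construct symmetric solutions $X_j$, with $j\le L$. Put $b_j(t)=\log G_j(t,0)-R^2$ and $\varrho=e^{R^2-R_0^2}$. By symmetry and incompressibility,
$$
F_j(t,0)=\operatorname{diag}\big(\varrho e^{b_j},\varrho^{-1}e^{-b_j}\big),\qquad b_j'(t)=\sigma_j(t,0). \tag{6.4}
$$
With an absolute constant $C_1$ fixed below, we maintain:

- **(I1)** $\|F_j\|_{(r_j)}\le(j+1)e^{C_1R^4}$, where $r_j=\varepsilon^{21j}r_0$.
- **(I2)** There is an admissible $\beta_j$ with $\beta_j(0)\le2j\delta$, $|\beta_j''|\le jR\delta$, and $\|b_j-b_0-\beta_j(\lambda\,\cdot)\|_{H^2(I)}\le j\varepsilon$.
- **(I3)** $X_j$ is controlled with error $je^{-R^5/10}$.

These hold for $j=0$, with $\beta_0=0$. Suppose they hold for some $j<L$, and write $F^\circ(t)=F_j(t,0)$. By (P1), (I2) and (6.4),
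$$
\|F^\circ\|_{H^2(I)}\le e^{CR^4}, \tag{6.5}
$$
where $C$ is independent of $j$ and $C_1$.

For $-N\le t'\le0$ set $\bar b(t')=b_j(t'/\lambda)-\beta_j(t')$. Extend $\bar b$ continuously by a constant to $t'<-N$. By (P2), (P3) and (I2),
$$
|\bar b|\le e^{-R/4}+e^R\tau+CL\varepsilon\le\varphi^3,\qquad |\bar b'|\le2e^R/\lambda\le\delta.
$$
So Lemma 5 applies to $b=\bar b+\beta_j$. We have $b(\lambda t)=b_j(t)$ for $t\ge-\tau$.

### 6.3 The cell in physical variables

Choose
$$
\ell=\varepsilon^{10}r_j,\qquad k=\varepsilon^{-20}/r_j,\qquad \mathsf K=\operatorname{diag}(k_1,k_2)=k\operatorname{diag}(\varphi\varrho,\varrho^{-1}).
$$
Thus $e^{-R^2}\le k_i/k\le e^{R^2}$ and $\ell/r_j=1/(k\ell)=\varepsilon^{10}$. Define
$$
\mathbf w(t,\alpha,\nu)=F^\circ(t)\mathsf K^{-1}y(\lambda t,\alpha,\nu).
$$

For $t\ge-\tau$ and fixed $\nu\in[-1,1]$, consider the map
$$
X^\nu=F^\circ a+\mathbf w(t,\mathsf Ka,\nu)=F^\circ\mathsf K^{-1}Y(\lambda t,\mathsf Ka,\nu),
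$$
carrying the linear temperature $\nabla\theta_0(0)\cdot a=-e^{R_0^2}a_2$.

Use the moving Eulerian coordinates $\alpha=k(\varphi e^{-b}x_1,e^bx_2)$. By Lemma 5(a), the Eulerian temperature is $e^{R^2}k^{-1}(\vartheta-\alpha_2)$. Direct differentiation gives
$$
U=\lambda\begin{pmatrix}b'-\partial_1\partial_2\Psi&-\varphi^{-1}e^{2b}\partial_2^2\Psi\\ \varphi e^{-2b}\partial_1^2\Psi&-b'+\partial_1\partial_2\Psi\end{pmatrix},\qquad
\begin{aligned}\Gamma_1&=\varphi e^{R^2-b}\partial_1\vartheta,\\ G&=e^{R^2+b}(1-\partial_2\vartheta).\end{aligned} \tag{6.6}
$$
Here the cell quantities are evaluated at time $\lambda t$.

The vorticity is $\omega=\lambda\varpi/\varphi$. Since $\lambda^2=\varphi^2e^{R^2}$, the first equation of (5.3) says that $\omega_t+u\cdot\nabla\omega=\partial_1\theta$. Thus $X^\nu$ is an exact Boussinesq flow. In Lagrangian terms,
$$
\det\nabla X^\nu=1,\qquad \operatorname{curl}\Big[(\nabla X^\nu)^T\big(X^\nu_{tt}-(\nabla\theta_0(0)\cdot a)e_2\big)\Big]=0. \tag{6.7}
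$$

**For $s\le s_R$, the pair in (6.6) satisfies (6.2).** The first three bounds follow directly from Lemma 5(b) and (5.2). For the defect, $s\lambda\le R^5$ gives
$$
|U^\flat|+s|\Gamma_1|+s^2|GU_{21}|\le R^C\lambda\delta,\qquad \sigma\ge\lambda(\beta_j'-2R\delta).
$$
If $\sigma<0$, then (5.1) forces $\beta_j\le1$, and so $s^2G\le R^C$. Therefore
$$
D\le R^C\lambda\delta=R^Ce^{3R}\le e^{4R}.
$$
This bound is independent of $j$, which is why the vorticities of the cells do not accumulate.

### 6.4 Localization

Fix a real radial function $\chi$ such that $\hat\chi\ge0$ is smooth and supported in the unit ball, and $\chi(0)=\int\hat\chi=1$. Then $|\chi|\le1$. For a profile
$$
f(t,\alpha,\nu)=\sum_{n\in\mathbb Z^2,\ p\ge1}f_{n,p}(t)e^{in\cdot\alpha}\nu^p,
$$
write $f^\sharp(t,a)=f(t,\mathsf Ka,\chi(a/\ell))$. On all of $I$, define
$$
W=\mathbf w^\sharp,\qquad \tilde X=X_j+W.
$$
The map $\tilde X$ is symmetric.

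Use the weight (4.2) with lattice $\mathsf K\mathbb Z^2$, radius $r=r_{j+1}=\varepsilon/k$, and $\rho=\varepsilon\ell$. By (4.3),
$$
A_m\lesssim\varepsilon^{-3}k/\ell. \tag{6.8}
$$
We now verify the hypotheses of Proposition 4 for $\tilde X$.

**Size of the layer.** Cauchy's estimates, Lemma 5(b), (6.3) and (6.5) give
$$
\|\mathbf w_{n,p}\|_{H^2(I)}\le e^{CR^4}k^{-1}e^{-|n|-p},\qquad \|\mathbf w_{n,p}\|_E\lesssim k^{-1}e^{-|n|-p}. \tag{6.9}
$$
On $[-1,-\tau]$, the second bound gains a factor $e^{-N/4}\le\varepsilon^{10}$.

The function $e^{i\mathsf Kn\cdot a}\chi(a/\ell)^p$ has $L^2$ norm at most $C\ell$. After multiplication by $|a|$, its norm is at most $C\ell^2$. Its Fourier transform has $L^1$ norm one and is supported in $|\xi-\mathsf Kn|\le p/\ell$. On that set,
$$
\log m(\xi)\le6M\varepsilon(|n|+p).
$$
Summing over $n$ and $p$, we obtain
$$
\begin{gathered}
\|W\|_m\lesssim\ell/k,\qquad \|a_iW\|_m\lesssim\ell^2/k,\\
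\|\nabla W\|_{(r_{j+1})}\le\tfrac12e^{C_1R^4},\qquad \int(m-1)\|\widehat{\nabla W}\|_{H^2(I)}\,d\xi\lesssim\varepsilon.
\end{gathered} \tag{6.10}
$$
This fixes $C_1$. Similarly, the envelope term $V=\nabla W-(\nabla_\alpha\mathbf w\,\mathsf K)^\sharp$ satisfies
$$
\int m\|\hat V\|_{H^2(I)}\,d\xi\lesssim(k\ell)^{-1}=\varepsilon^{10}. \tag{6.11}
$$

Since $d(\xi)\le|\xi|$, we have $m(\xi)\le e^{\varepsilon r_j|\xi|}$, and hence $m-1\le\varepsilon e^{r_j|\xi|}$. Also $\|\nabla\theta_0\|_{(1)}\le Ce^{R_0^2}$, uniformly in $\varsigma$. By (I1) and (6.10), the integral in (4.4) is therefore $\lesssim\varepsilon$ for $\tilde X$. Moreover, $\|\nabla\tilde X\|_{(0)}+\|\nabla\theta_0\|_{(0)}\le M$.

**The error.** We claim that
$$
\|\mathcal F(\tilde X)\|_m^*\lesssim\varepsilon^{10}\ell/k. \tag{6.12}
$$
By (2.2), $\mathcal F(\tilde X)=\mathcal LW+\mathcal B(W,W)$, where $\mathcal L$ is taken at $X_j$.

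First replace $F_j$ and $\nabla\theta_0$ in $\mathcal L$ by their values at $a=0$. Use
$$
e^{ia\cdot\xi}-1=i\,a\cdot\xi\int_0^1e^{iha\cdot\xi}\,dh,
$$
and note that multiplication by $e^{iha\cdot\xi}$ has norm at most $e^{\varepsilon r_j|\xi|}$ in the weighted spaces. By (I1) and (6.10), this replacement costs $\lesssim r_j^{-1}\ell^2/k=\varepsilon^{10}\ell/k$.

Next replace $\nabla W$ in $\mathcal B(W,W)$ by $(\nabla_\alpha\mathbf w\,\mathsf K)^\sharp$. By (6.11), this also costs $\lesssim\varepsilon^{10}\ell/k$.

What remains is $\mathbb Pf^\sharp+\mathbb Q\tilde f^\sharp$, where
$$
\begin{aligned}
f&=F^\circ\mathbf w_{tt}-F^\circ_{tt}\mathbf w+\mathbf w_2\nabla\theta_0(0)+(\nabla_\alpha\mathbf w\,\mathsf K)^T\mathbf w_{tt},\\
\tilde f&=\operatorname{adj}(F^\circ)\mathbf w+\tfrac12\operatorname{adj}(\nabla_\alpha\mathbf w\,\mathsf K)\mathbf w.
\end{aligned}
$$
By (4.1) and (6.9),
$$
\|f_{n,p}\|_{E_0}+\|\tilde f_{n,p}\|_E\lesssim k^{-1}e^{-(|n|+p)/2}.
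$$
On $[-1,-\tau]$ there is an additional factor $\varepsilon^{10}$, which suffices there.

For $t\ge-\tau$, subtract from (6.7) the same identities with $\nu=0$. It follows that $f(t,\mathsf Ka,\nu)$ is curl free and $\tilde f(t,\mathsf Ka,\nu)$ is divergence free. Both are odd in $a$. So their coefficients vanish for $n=0$, and
$$
f_{n,p}\parallel\mathsf Kn,\qquad \tilde f_{n,p}\perp\mathsf Kn.
$$
At a frequency $\xi$ with $|\xi-\mathsf Kn|\le p/\ell$, the projections $\mathbb P$ and $\mathbb Q$ therefore gain the factor
$$
\frac{p}{\ell|\mathsf Kn|}\lesssim p\,\varepsilon^{10}
$$
on $f_{n,p}$ and $\tilde f_{n,p}$ respectively. Summation proves (6.12).

**Pointwise control.** Put $\tilde F=\nabla\tilde X$. We compare the triple $(\tilde F,\tilde F_t,\nabla\theta_0)$ with that of a known flow.

- If $s>s_R$, Lemma 5(b) shows that it differs from the triple of $X_j$ by at most $e^{CR^4-R^5/2}$.
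- If $s\le s_R$ and $|a|\ge\varepsilon^5r_j$, then $|\chi(a/\ell)|\le C\varepsilon^5$. By (6.9) and (6.11), it differs from the triple of $X_j$ by $\lesssim\varepsilon^5$.
- If $s\le s_R$ and $|a|<\varepsilon^5r_j$, take $\nu=\chi(a/\ell)$. By (I1) and (6.11), it differs by $\lesssim\varepsilon^5$ from $(\nabla X^\nu,\nabla X^\nu_t,\nabla\theta_0(0))$.

The comparison triples have size at most $e^{CR^4}$, and their first matrices have determinant one. So passing to $(U,\Gamma)$ multiplies these errors by at most $e^{CR^4}$. By (I3) and Section 6.3, $\tilde X$ is controlled with error $(j+\frac12)e^{-R^5/10}$. Lemma 7 then gives (C1)–(C3).

### 6.5 Closing the induction

By (6.8) and (6.12), $A_m\|\mathcal F(\tilde X)\|_m^*\lesssim\varepsilon^7$. Proposition 4 and Lemma 3 now give a symmetric solution $X_{j+1}=\tilde X+w$ with
$$
\|w\|_m\lesssim\varepsilon^{10}\ell/k,\qquad \|\nabla w\|_{(r_{j+1})}\lesssim\varepsilon^7. \tag{6.13}
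$$
Together with (6.10) and the pointwise control of $\tilde X$, this proves (I1) and (I3) for $j+1$.

Since $\chi(0)=1$ and $y(t,0,\nu)=0$, Lemma 5(c) gives, on all of $I$,
$$
\tilde F(t,0)=F^\circ(t)\operatorname{diag}\big(e^{\gamma(\lambda t)},e^{-\gamma(\lambda t)}\big).
$$
By (6.13), $G_{j+1}(t,0)>0$ and $\|b_{j+1}-b_j-\gamma(\lambda\,\cdot)\|_{H^2(I)}\le\varepsilon$. This proves (I2) with $\beta_{j+1}=\beta_j+\gamma$. It also shows that
$$
0.8\delta\le b_{j+1}(0)-b_j(0)\le2\delta.
$$

Stop at the first $J$ for which $b_J(0)\ge R^4-R^2$. Then $J\le L$. Put $X^+=X_J$. We check that $X^+$ has property $P(R^2)$.

Condition (P3) holds because the overshoot is at most $2\delta\le e^{-R^2/4}$. Condition (P2) follows from (I3) and Lemma 7. Condition (P1) follows from $(L+1)e^{C_1R^4}\le e^{R^6}$ and
$$
\log(1/r_J)\le e^R+21LR^{27}\le e^{-R/2}N\le e^{R^2}. \tag{6.14}
$$

Finally, each increment $W+w$ has $\|\cdot\|_m$ norm at most one, by (6.10) and (6.13). By (6.3), its norm in $H^2(-1,-\tau;H^p)$ is at most $C_pr_J^{-p}e^{-N/8}$. Summing at most $e^{R^2}$ increments and using (6.14) proves (6.1). This completes the proof of Proposition 6. ∎

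## 7. Proof of Theorem 1

**The starting solution.** Fix $R_0$ as in Proposition 6. Use the norms of Section 4 with $\mu=1$, $r=1$ and $\rho=0$.

We have $\theta_0=\partial_2\Pi$, where $\Pi=\frac12e^{R_0^2}e^{-a_2^2-\varsigma^2a_1^2}$. Hence
$$
\mathcal F(\mathrm{id})=-\mathbb P(\theta_0e_2)=\mathbb P(\partial_1\Pi\,e_1),
$$
so $\|\mathcal F(\mathrm{id})\|_m^*=O(\varsigma^{1/2})$ as $\varsigma\to0$.

At the identity,
$$
\mathcal Lw=\mathbb P[w_{tt}+w_2\nabla\theta_0]+\mathbb Qw.
$$
Multiplication by $\nabla\theta_0$ is bounded in the weighted Fourier space, uniformly in $\varsigma$. To solve $\mathcal Lw=f$, set $\mathbb Qw=\mathbb Qf$ and solve the linear ordinary differential equation for $\mathbb Pw$ with zero data at $t=-1$. This defines a right inverse that preserves symmetry and is bounded uniformly in $\varsigma$.

Lemma 3 and the contraction principle give a symmetric solution $X^0$ with $\|\nabla X^0-\mathrm{Id}\|_{(1)}\to0$ as $\varsigma\to0$. In this limit $U$ and $\Gamma_1$ tend to zero uniformly, $G$ stays bounded, and $G(0,0)\to e^{R_0^2}$. Fix $\varsigma$ so small that $X^0$ has property $P(R_0)$.

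**The limit.** Let $R_{n+1}=R_n^2$ and $\tau_n=e^{-2R_n}$. Proposition 6 gives solutions $X^n$ with property $P(R_n)$.

For each fixed $p$, the right sides of (6.1) are summable in $n$. Since $\tau_n\downarrow0$, the sequence $X^n-a$ converges in $H^2(-1,t_1;H^p)$ for every $t_1<0$ and every $p$. The limit $X$ is a symmetric solution on $[-1,0)$. By Section 2, it defines a solution
$$
(u,\theta)\in C^\infty([-1,0);H^\infty(\mathbb R^2))
$$
of (1.1).

The bound $D\le\Omega(s)$ passes to the limit. By (2.3), each of $|\partial_2u_1|$, $|\partial_1u_2|$ and $s|\partial_1\theta|$ is at most $\Omega(s)$. Since $3c_1\le c$, this gives (1.3) after shifting time by one.

**Blowup.** By (P2), (P3) and (6.4), $G^n(-\tau_n,0)\ge\frac12e^{R_n^2}$. By (6.1),
$$
|\nabla(X-X^n)(-\tau_n,0)|\to0.
$$
Since $G(t,0)=e^{R_0^2}F_{11}(t,0)$, it follows that $G(-\tau_n,0)\to\infty$.

Moreover,
$$
\frac d{dt}\log G(t,0)=\sigma(t,0)\ge-\Omega(s),
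$$
and $\Omega$ is integrable. Hence $-\partial_2\theta(t,0)=G(t,0)\to\infty$ as $t\uparrow0$. ∎
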